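\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\ax}{\mathscr{A}}
\newcommand{\nn}{\mathscr{N}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\bd}{\partial}
\newcommand{\sm}{\smallsetminus}
\newcommand{\ve}{\varepsilon}
\newcommand{\bit}{\itshape\bfseries}

\begin{document}

\title[On Margulis tubes and complexity]{On Margulis tubes and the complexity of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete finite volume manifold of dimension $n \geq 4$ and pinched negative curvature is homotopy equivalent to a simplicial complex of bounded degree whose number of vertices is at most a constant times the volume. No lower bound on the injectivity radius is assumed. This proves the non-arithmetic case of Gelander's conjecture on the homotopy type of locally symmetric manifolds, and so completes the proof of the conjecture. The argument rests on the additive structure of the return times of the screw motion that generates a Margulis tube. We also extend Gromov's linear bound for the diameter of a closed negatively curved manifold in terms of its volume from dimensions $n \geq 8$ to the optimal range $n \geq 4$.
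\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $M$ be a complete Riemannian $n$-manifold of finite volume whose sectional curvature $K$ is non-positive and bounded below. A {\bit $(\Delta,v)$-complex} is a simplicial complex with at most $v$ vertices, each lying on at most $\Delta$ edges. If $M$ is closed, the nerve of an efficient cover by small balls is a $(\Delta, C \vol M)$-complex homotopy equivalent to $M$, but the constant $C$ blows up as the injectivity radius tends to zero. In dimension $3$ this cannot be avoided, because hyperbolic Dehn filling produces infinitely many homotopy types of bounded volume. Gelander \cite{Ge} conjectured that there are no other exceptions among locally symmetric manifolds:

\medskip
\noindent
{\it For every symmetric space $S$ of non-compact type there are constants $\Delta, C$ such that every irreducible finite volume manifold $M$ covered by $S$, assumed arithmetic if $\dim S=3$, is homotopy equivalent to a $(\Delta, C \vol M)$-complex.}
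\medskip

He proved this for non-compact arithmetic manifolds. Fr\k{a}czyk \cite{F} treated arithmetic $3$-manifolds, and Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} settled the arithmetic case in full, using number theory to control short geodesics. What remains is the case of non-arithmetic manifolds of rank one and dimension $n \geq 4$. Here closed geodesics can be arbitrarily short \cite{Ag,BT,BHW}, and the results known to us concern the manifold with the Margulis tubes around these geodesics removed. In this way one gets a complex of linear size with the correct fundamental group \cite{BGLM,Ge}. The strongest such result, due to Bader, Gelander and Sauer \cite{BGSa}, gives a model of linear size for the thick part together with its boundary, in variable negative curvature. This suffices to bound homology and to count homotopy types. It does not give a model for $M$, since to restore a tube one must attach a cell along a meridian sphere, which may run over the boundary of the tube a very large number of times.

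In \S \ref{sec:ha} we show that the tubes can be restored at linear cost:

\begin{thmA}
For every $n \geq 4$ and $b \geq 1$ there are constants $\Delta, C$ such that every complete $n$-manifold $M$ of finite volume with $-b^2 \leq K \leq -1$ is homotopy equivalent to a $(\Delta, C \vol M)$-complex.
\end{thmA}

\noindent
Together with the arithmetic case, this proves Gelander's conjecture (Corollary \ref{gel}).

The method has a parallel in the work of Erlandsson and Zakeri \cite{EZ} on a screw translation $g$ of $\HH^4$ with irrational angle $\alpha$. Building on a description due to Susskind, they read off the shape of the Margulis region from the {\bit return times} of a point $x$, the integers $j$ for which $g^j(x)$ is close to $x$. These integers are governed by the continued fraction denominators of $\alpha$, and although the denominators can be very irregular, they lead to bounds that are universal in $\alpha$. We likewise study the return times for the generator of a tube. In place of continued fractions we use the Freiman--Ruzsa theorem, which writes each return time as a combination of boundedly many basic ones. In \S \ref{sec:ca} we regard the coefficients as digits and erase them one at a time. This cuts up a simplex so that the pieces involve only $N^\eta$ of the $N$ available return times, with $\eta$ as small as we like (Theorem \ref{thin}). As one moves into a tube, $N$ grows exponentially while the number of unit balls needed to cover a cross-section decays exponentially. For small $\eta$ the decay wins.

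Additive relations among return times also control the depth of a tube, and for this no pinching is needed. In \S \ref{sec:geo} we prove

\begin{thmB}
For every $n \geq 4$ there is a constant $C$ such that every closed $n$-manifold $M$ with $-1 \leq K<0$ satisfies
$$
\diam M \leq C \vol M.
$$
\end{thmB}

\noindent
Gromov \cite{Gr} proved this inequality in 1978 for $n \geq 8$. For $4 \leq n \leq 7$ he obtained it with a fractional power of the diameter on the left. To our knowledge the linear bound in these dimensions was available only when the curvature is bounded away from zero (compare \cite{BS,Re}).

Both theorems fail for $n=3$, by Dehn filling. In both the linear growth is optimal. Indeed, in every dimension there is a closed hyperbolic manifold whose fundamental group maps onto a free group of rank two \cite{L}. It has finite covers whose first Betti number grows linearly in the volume, and cyclic covers whose diameter does.

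Some of the ingredients have precedents. Lemma \ref{big} is a form of an estimate of Reznikov \cite{Re}, and its use of an invariant subspace goes back to \cite{Gr}. That the elements of small displacement form an approximate group is exploited by Breuillard, Green and Tao \cite{BGT}. Theorem \ref{thin} is similar in spirit to the rebuilding of classifying spaces in \cite{ABFG}, and the rounding in Lemma \ref{round} is akin to the comparison of a periodic metric with its stable norm \cite{Bu}.

\section{Preliminaries}
\label{sec:p}

Until \S \ref{sec:geo}, $M=X/\Gamma$ is as in Theorem A, with $X$ its universal cover and $d$ the distance in $X$. The letter $C$ denotes constants which depend only on $n$, $b$ and the auxiliary parameters fixed up to that point. They never depend on $M$. General references are \cite{BGSc} and \cite{Bo}.

\subsection*{Pinched Hadamard manifolds}

We use three standard facts. First, by volume comparison, a ball of radius $s$ in $X$ contains at most $Ce^{nbs}$ points of a $\delta$-separated set, where $C$ also depends on $\delta$. Second, the nearest point projection $\pi$ onto a closed convex set $H$ has local Lipschitz constant at most $1/\cosh d(x,H)$ at $x$. Integrating along a geodesic gives
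\begin{equation}\label{proj}
d(\pi x,\pi y) \leq 2\, e^{d(x,y)-d(x,H)} \, d(x,y).
\end{equation}
Third, if every geodesic segment with endpoints in a set $T$ stays within distance $\delta$ of $T$, then the closed convex hull of $T$ lies within distance $C(n,b,\delta)$ of $T$ \cite[\S 2.5]{Bo}.

\subsection*{The Margulis region}

Every non-trivial element of $\Gamma$ lies in a unique maximal elementary subgroup $G$, which is its own normalizer. Either $G$ is {\bit loxodromic}, that is, infinite cyclic with an invariant axis $\ax$, or $G$ is {\bit parabolic} and preserves the horospheres based at a point $\xi$ at infinity. To move a point {\bit inward} is to move it along the perpendicular to $\ax$, or along the ray to $\xi$. Put
$$
\phi_G(x)=\min_{g \in G \sm \{1\}} d(x,gx).
$$
By the Margulis lemma there is an $\ve \in (0,1]$, depending only on $n$ and the lower curvature bound, such that the {\bit Margulis regions} $T_G=\{\phi_G<\ve\}$ are pairwise disjoint.

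We measure depth in $T_G$ by the number of returns
$$
\nu_G(x)=\# \{ g \in G : d(x,gx)<\ve \}.
$$
For $N \geq 2$ let $T_G(N)$ be the open set $\{\nu_G \geq N\}$, and let $H_G(N)$ be its closed convex hull. Thus $T_G(2)=T_G$. For $P \subset \ZZ$ we write $|P|$ for the cardinality and $qP$ for the $q$-fold sum $P+\cdots+P$.

\begin{lemma}\label{nu}
\mbox{}
\begin{enumerate}
\item[(i)]
$\# \{ g \in G: d(x,gx) \leq s \} \leq Ce^{nbs} \nu_G(x)$. Consequently,
$$
\nu_G(y) \leq Ce^{2nb\, d(x,y)} \nu_G(x).
$$
\item[(ii)]
The function $\nu_G$ does not decrease under inward motion, and every outward ray leaves $T_G$ for good. If $G$ is parabolic, $\nu_G \to \infty$ along every inward ray.
\item[(iii)]
Suppose $G$ is loxodromic, $x \in T_G$, and $q \geq 1$ is an integer. If $x'$ is obtained by moving $x$ inward a distance $\log(12q)$, then $\nu_G(x') \geq q\, \nu_G(x)$.
\item[(iv)]
$H_G(N)$ lies within distance $C$ of $T_G(N)$.
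\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take a maximal $\ve$-separated set among the points of $Gx$ within distance $s$ of $x$. It has at most $Ce^{nbs}$ points, and the open $\ve$-ball about each contains exactly $\nu_G(x)$ points of $Gx$. The second inequality follows by taking $s=\ve+2d(x,y)$.

Moving $x$ inward a distance $t$ to $x'$ is the projection onto a $G$-invariant convex set, namely a neighborhood of $\ax$ or a horoball. So it increases no displacement, and \eqref{proj} gives
\begin{equation}\label{in}
d(x',gx') \leq 6e^{-t} d(x,gx) \qquad \text{whenever} \ d(x,gx) \leq 1.
\end{equation}
Fixing $x'$, we see that $t$ is bounded as long as $x \in T_G$. In the parabolic case, \eqref{proj} also shows that $d(x',gx') \to 0$ as $t \to \infty$ for fixed $x$ and $g$. This proves (ii).

For (iii), identify $G$ with $\ZZ$ and let $P,P'$ be the sets counted by $\nu_G(x),\nu_G(x')$. By \eqref{in} and the triangle inequality, $2qP \subset P'$. Finite non-empty sets of integers satisfy $|P_1+P_2| \geq |P_1|+|P_2|-1$. Hence $|P'| \geq 2q(|P|-1) \geq q|P|$.

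Finally, by (ii), $T_G(N)$ contains the inward segments or rays from any two of its points. In the loxodromic case it also contains $\ax$ unless it is empty. Triangles and quadrilaterals in $X$ are uniformly thin, so $T_G(N)$ is uniformly quasiconvex (compare \cite[\S 5]{EZ}). This gives (iv).
\end{proof}

\subsection*{Loxodromics as screw motions}

Let $G=\langle \gamma \rangle$ be loxodromic with translation length $\ell<\ve$. Parametrize $\ax$ by arclength $z$ and identify its normal spaces with $\RR^{n-1}$ by parallel transport. The normal exponential map gives cylindrical coordinates $(\rho,u,z)$ on $X \sm \ax$, where $\rho$ is the distance to $\ax$ and $u \in S^{n-2}$. In these coordinates
$$
\gamma: (\rho,u,z) \mapsto (\rho,Ru,z+\ell), \qquad R \in \operatorname{O}(n-1).
$$
Part (i) of the next lemma is the counterpart of the universal upper bound in \cite{EZ}.

\begin{lemma}\label{screw}
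\mbox{}
\begin{enumerate}
\item[(i)]
$\phi_G \leq C \ell^{1/n} e^{b\rho}$.
\item[(ii)]
There is a $G$-invariant function $\Theta: X \sm \ax \to [0,1]$ which is constant on normal rays, takes both values $0$ and $1$, and has local Lipschitz constant at most $Ce^{-\rho}$ where $\rho \geq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A variation $(\dot u,\dot z)$ determines a Jacobi field $J$ perpendicular to a normal ray, with $|J(0)|=|\dot z|$, $|J'(0)|=|\dot u|$ and $J(0) \perp J'(0)$. In a parallel frame, the inequality $|J''| \leq b^2|J|$ gives
\begin{gather*}
|J(t)| \leq e^{bt}(|\dot z|+|\dot u|), \\
|J(t)-J(0)-tJ'(0)| \leq (\cosh bt-1)(|\dot z|+t|\dot u|).
\end{gather*}
At $t_0=1/(2b)$ the second estimate implies $|J(t_0)| \geq t_0|\dot u|/2$. Since $K \leq -1$, the function $|J|$ is non-decreasing and $|J|'' \geq |J|$. Therefore
\begin{equation}\label{jac}
|J(t)| \geq e^t |\dot u|/C \qquad (t \geq 1).
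\end{equation}

Let $Q=\lceil \ell^{-1/n} \rceil$. Dirichlet's theorem, applied to the arguments of the eigenvalues of $R$, gives $1 \leq j \leq Q^{n-1}$ with $\|R^j-I\| \leq 2\pi/Q$. By the upper bound for $|J|$,
$$
d(x,\gamma^j x) \leq Ce^{b\rho}\big(j\ell+\|R^j-I\|\big) \leq C\ell^{1/n}e^{b\rho}.
$$

For (ii), choose an $R$-invariant subspace of $\RR^{n-1}$ of dimension $1$ or $2$. It is a proper subspace because $n \geq 4$. Let $\Theta$ be the length of the orthogonal projection of $u$ onto it, and apply \eqref{jac}.
\end{proof}

\subsection*{Progressions}

A {\bit progression} of rank $k$ is a set of integers of the form $\{ q_0+a_1q_1+\cdots+a_kq_k : a_i \in \ZZ, \ 0 \leq a_i \leq N_i \}$. It is {\bit proper} if these sums are distinct. We need the following form of Freiman's theorem, due to Ruzsa \cite{Ru}, along with Pl\"unnecke's inequality; see \cite[Chapters 5 and 6]{TV}.

\begin{theorem}\label{fr}
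Let $P=-P$ be a finite set of integers with $0 \in P$ and $|2P| \leq A|P|$. Then $|5P| \leq A^5|P|$, and $4P$ contains a proper progression of rank at most $C$ and cardinality at least $|P|/C$, where $C$ depends only on $A$.
\end{theorem}

\subsection*{Complexes and moves}

For a torsion-free group $G$, a {\bit $G$-complex} will mean a simplicial complex on which $G$ acts simplicially, freely on the vertices, and with finitely many orbits of simplices. The action is then free on the whole complex.

A {\bit move} from a $G$-complex $Y$ to a $G$-complex $Y^+$ consists of an invariant subdivision $Y'$ of $Y$ and an equivariant simplicial map $f: Y' \to Y^+$. Send each vertex of $Y'$, equivariantly, to a vertex of the smallest simplex of $Y$ containing it. This defines a simplicial homotopy equivalence $g: Y' \to Y$. The {\bit trace} of the move is obtained from the disjoint union of $Y$, $Y'$ and $Y^+$ by adding the simplices
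$$
\tau \cup g(\tau) \quad \text{and} \quad \tau \cup f(\tau) \qquad (\tau \ \text{a simplex of} \ Y')
$$
and their faces. Its two halves meet in $Y'$, and they deformation retract linearly onto $Y$ and $Y^+$ by means of $g$ and $f$. Since $g$ is a homotopy equivalence, so is the inclusion of $Y'$ in the first half. Hence {\it the inclusion of $Y^+$ in the trace is a homotopy equivalence}.

Our complexes will at first have vertices of large degree. The following lemma, proved in the Appendix, removes them at a polynomial local cost. Let $\beta(v)$ denote the number of vertices within $4$ edges of a vertex $v$.

\begin{lemma}\label{deg}
Let $Z$ be a $\Gamma$-complex of dimension at most $k$. Then $Z/\Gamma$ is homotopy equivalent to a $(C, \, C\sum_v \beta(v)^{(k+1)^2})$-complex, where the sum is over the orbits of vertices and $C$ depends only on $k$.
\end{lemma}

\section{Combinatorial analysis of the return times}
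\label{sec:ca}

By Lemma \ref{nu}(i), the set of return times of a point has bounded doubling. We first show that such a set can be contracted to $0$ in boundedly many steps, in such a way that pairs with a given difference produce few new differences.

\begin{lemma}[Erasing digits]\label{dig}
Let $P$ be as in Theorem \ref{fr} and let $\eta>0$. There are integers $h,C$, bounded in terms of $A$ and $\eta$, and maps $p_0,\ldots,p_h: P \to CP$ with $p_0=\operatorname{id}$ and $p_h=0$, such that for every $s \in \ZZ$ the set
$$
\{ p_i(j)-p_{i'}(j') : j,j' \in P, \ j-j'=s, \ |i-i'| \leq 1 \}
$$
has at most $C|P|^\eta$ elements.
\end{lemma}

\begin{proof}
Let $P_0 \subset 4P$ be the progression of Theorem \ref{fr}. Choose a maximal $F \subset P$ for which the translates $j+P_0$, $j \in F$, are disjoint. They lie in $5P$, so $|F| \leq C$. By maximality, $P \subset F+P_0-P_0$. Take as generators those of $P_0$ together with the elements of $F$, the latter with coefficients $0, \pm 1$. We obtain a homomorphism $\psi: \ZZ^h \to \ZZ$ and a box $Q=\{ a \in \ZZ^h: |a_i| \leq N_i \}$ such that
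\begin{equation}\label{box}
h \leq C, \qquad |Q| \leq C|P|, \qquad P \subset \psi(Q) \subset CP.
\end{equation}

We can further arrange that every $N_i$ is less than $B=\lceil |P|^\eta \rceil+1$. Indeed, if $B^e \leq N_i<B^{e+1}$ with $e \geq 1$, replace the corresponding generator $q$ by $q,Bq,\ldots,B^eq$, with coefficient bounds $B-1,\ldots,B-1,\lfloor N_i/B^e \rfloor$. The resulting coefficients of $q$ include all integers in $[-N_i,N_i]$ and lie in $[-2N_i,2N_i]$. The size of the box is multiplied by at most $3 \cdot 2^e$, and $e \leq C$ because $N_i \leq C|P|$. So \eqref{box} persists.

For each $j \in P$ choose a digit vector $a(j) \in Q$ with $\psi(a(j))=j$. Let $\pi_i: \ZZ^h \to \ZZ^h$ replace the first $i$ coordinates by $0$, and define $p_i(j)=\psi(\pi_i a(j))$.

If $j-j'=s$, then $a(j)-a(j')$ belongs to the set $F_s=(Q-Q) \cap \psi^{-1}(s)$. The sums $w+a(j)$ with $w \in F_s$ and $j \in P$ are distinct, since applying $\psi$ recovers $j$. They lie in a box of size at most $3^h|Q|$. Hence $|F_s| \leq C$. For $|i-i'| \leq 1$, the vector $\pi_i a(j)-\pi_{i'}a(j')$ differs from $\pi_i(a(j)-a(j')) \in \pi_i(F_s)$ in at most one coordinate, and there by less than $B$. This leaves at most $CB$ possibilities.
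\end{proof}

If $f$ maps the vertices of a complex $Y$ to a set, we write $f(Y)$ for the complex whose simplices are the images of those of $Y$.

\begin{theorem}[Thinning]\label{thin}
Given $D \geq 1$ and $\eta>0$, there is a constant $L=L(n,b,D,\eta) \geq 1$ with the following property. Let $G=\langle \gamma \rangle$ be loxodromic, and let $\Omega \subset X$ be a finite union of $G$-orbits, any two of them at distance at least $1/4$, with $\nu_G \leq N$ on $\Omega$. Let $Y$ be a $G$-complex of dimension at most $D$, and let $f$ be an equivariant map from its vertices to $\Omega$ which sends adjacent vertices to points at distance at most $1$.

Then $f$ extends to an equivariant map from the vertices of an invariant subdivision $Y'$ to $\Omega$, such that
\begin{enumerate}
\item[(i)]
each simplex of $Y$ contains at most $L$ simplices of $Y'$, and $f$ maps the vertices of $Y'$ in it to a set of diameter at most $L$;
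\item[(ii)]
every vertex of $f(Y')$ has degree at most $LN^\eta$.
\end{enumerate}
\end{theorem}

Note that nothing is assumed about the degrees of $Y$.

\begin{proof}
We work by induction over the skeleta. Suppose the $(k-1)$-skeleton has been subdivided and $f$ extended, so that (i) holds with a constant $L_{k-1}$ and the image complex $I$ has degrees at most $L_{k-1}N^{(k-1)\eta/D}$. For $k=1$ we can take $L_0=1$.

Fix a base point in each orbit of $\Omega$. In each orbit of $k$-simplices of $Y$, choose a simplex $\sigma$ with a vertex that $f$ maps to a base point $o$, and assign $\sigma$ to $o$. The vertices of the subdivided boundary $\bd \sigma$ are mapped into the closed ball $U$ of radius $s_0=L_{k-1}+1$ about $o$.

We treat all the simplices assigned to $o$ together. At most $C$ orbits in $\Omega$ meet $U$. Let $\Omega_o$ be their union, and pick one point $o_\mu \in U$ in each. Define $\iota: \Omega_o \to \ZZ$ by $\iota(\gamma^j o_\mu)=j$. Then $\iota$ maps $\Omega_o \cap U$ into the set of return times
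$$
P=\{ j \in \ZZ: d(o,\gamma^j o) \leq 2s_0 \}.
$$
By Lemma \ref{nu}(i), $\nu_G(o) \leq |P| \leq |2P| \leq C\nu_G(o)$. Let $p_0,\ldots,p_h$ be the maps given by Lemma \ref{dig} for this $P$ and the exponent $\eta/D$. Let $S$ be the set of differences $\iota(y)-\iota(y')$, where $y,y' \in \Omega_o$ are equal or adjacent in $I$. By equivariance, $|S| \leq CN^{(k-1)\eta/D}$.

Divide each $\sigma$ assigned to $o$ into a collar $\bd \sigma \times [-1,h]$, whose outer boundary $\bd \sigma \times \{-1\}$ is $\bd \sigma$, and a central cone over $\bd \sigma \times \{h\}$. Give each layer $\bd \sigma \times \{i\}$, $i \in \ZZ$, the subdivision of $\bd \sigma$, and triangulate the prisms between consecutive layers without new vertices. Send the apex of the cone to $o$, and set
$$
f(w,i)=\gamma^{\, p_i(\iota f(w))}\, o \qquad (0 \leq i \leq h)
$$
for every vertex $w$ of the subdivided $\bd \sigma$. Extend the subdivision and the map to the translates of $\sigma$ by equivariance. Since $h \leq C$ and the $p_i$ take values in $CP$, property (i) holds with a new constant.

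It remains to count the new edges of the image. An edge between the layers $-1$ and $0$ is mapped to a translate of $\{ o_\mu,\gamma^s o \}$ with $s \in S$. The central cone is mapped to $o$. Every other new edge is mapped to a translate of $\{ o,\gamma^s o \}$, where $s=p_i(j)-p_{i'}(j')$ with $j-j' \in S$ and $|i-i'| \leq 1$. By Lemma \ref{dig}, the simplices assigned to $o$, however many they are, contribute at most
$$
C|S|\,|P|^{\eta/D} \leq CN^{k\eta/D}
$$
orbits of edges, all with endpoints in $\Omega_o$. A given orbit of $\Omega$ lies in $\Omega_o$ for at most $C$ base points $o$, and an orbit of edges adds at most $2$ to the degree of a vertex. So the new image has degrees at most $CN^{k\eta/D}$, which completes the induction.
\end{proof}

Near the axis we will need a second, simpler kind of move. A {\bit complex on $\ZZ$} is a $\ZZ$-complex with vertex set $\ZZ$ and the action by translations.

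\begin{lemma}[Shortening]\label{short}
Let $B \geq 2$ and $i \geq 1$ be integers. Let $Y$ be a complex on $\ZZ$ of dimension at most $D$, with $s$ orbits of simplices, all of diameter at most $B^i$. Then there is a move from $Y$ to a complex on $\ZZ$ of dimension at most $D$, with at most $Cs$ orbits of simplices, all of diameter at most $B^{i-1}$. Its subdivision has at most $CB^Ds$ orbits of simplices. Here $C$ depends only on $D$.
\end{lemma}

\begin{proof}
Parametrize the simplex with vertices $j_0<\cdots<j_k$ by $1 \geq t_1 \geq \cdots \geq t_k \geq 0$. The hyperplanes $Bt_\mu \in \ZZ$ and $B(t_\mu-t_{\mu'}) \in \ZZ$ cut it into $B^k$ simplices, each a translate of one of $k!$ models. This is the standard edgewise subdivision. It is compatible with faces, so it defines an invariant subdivision $Y'$.

The affine function $u=j_0+\sum t_\mu(j_\mu-j_{\mu-1})$ varies by at most $(j_k-j_0)/B \leq B^{i-1}$ on each small simplex. Put $f=\lfloor u \rfloor$ on the vertices of $Y'$. Then the simplices of $f(Y')$ have diameter at most $B^{i-1}$. For a finite set $F \subset \RR$, the sets $\lfloor F+a \rfloor$ with $a \in \RR$ fall into at most $|F|$ translation classes. Thus each orbit of simplices of $Y$ gives at most $C$ orbits in $f(Y')$.
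\end{proof}

\section{Homotopical analysis of the thin part}
\label{sec:ha}

\subsection*{A cover by convex sets}

By Lemma \ref{nu}(i) and (iv), we can fix an integer $\nu_0=\nu_0(n,b) \geq 2$ such that the $3$-neighborhood of $H_G=H_G(\nu_0)$ lies in $T_G$ for every $G$. These neighborhoods are therefore disjoint. From now on we consider only those $G$ with $H_G \neq \emptyset$. Let $H_G^+$ be the open $1$-neighborhood of $H_G$. If $x$ lies in no $H_G$, then
\begin{equation}\label{thick}
d(x,gx) \geq \ve/\nu_0 \qquad \text{for all} \ g \in \Gamma \sm \{1\},
\end{equation}
since otherwise the first $\nu_0$ powers of $g$ would all move $x$ less than $\ve$.

Fix $r=r(n,b)>0$ with $r<\min\{1/4,\ve/\nu_0\}$ and $2rb\coth(b/2)<1$. Among the points at distance at least $1+r/4$ from every $H_G$, choose a maximal $\Gamma$-invariant $r/4$-separated set. It has at most $C \vol M$ orbits. By {\it the balls} we mean the open balls of radius $r$ centered at its points.

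A point outside all the $H_G^+$ lies within $r/2$ of a center. So the balls and the sets $H_G^+$ form an open cover of $X$ by convex sets, and the nerve $\nn$ of this cover is contractible. Let $\nn_0$ be the nerve of the balls alone. It is a $\Gamma$-complex whose degrees and dimension are at most a constant $D=D(n,b)$. Let $Y_G \subset \nn_0$ be the nerve of the intersections of the balls with $H_G^+$. The $Y_G$ are disjoint, and $\nn$ is obtained from $\nn_0$ by attaching a cone over each of them. If $V_G$ is the number of $G$-orbits of vertices of $Y_G$, then
\begin{equation}\label{sum}
\sum_G V_G \leq C \vol M,
\end{equation}
the sum being over conjugacy classes. We identify each vertex of $\nn_0$ with the center of its ball.

\begin{lemma}\label{collar}
The complex $Y_G$ is contractible if $G$ is parabolic, and connected if $G$ is loxodromic.
\end{lemma}

\begin{proof}
By the nerve theorem, $Y_G$ is homotopy equivalent to the part $U$ of $H_G^+$ covered by the balls. The rays normal to $H_G$ identify $X \sm H_G$ with $\bd H_G^+ \times (0,\infty)$. Suppose $x \in H_G^+$ lies in the ball with center $y$. Let $\pi x$ be the projection of $x$ to $H_G$ and let $e$ be the outward direction of the normal ray at $x$. On the ball, the Hessian of $d(\cdot,\pi x)$ is at most $b \coth(b/2)$. Hence
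$$
1+r/4 \leq d(y,\pi x) \leq 1+\langle e,\exp_x^{-1}y \rangle+\tfrac12 r^2 b \coth(b/2).
$$
By the choice of $r$, the inner product is positive, so the ray is approaching $y$ at $x$. Thus a normal ray which is in a ball at some time $t<1$ stays in it up to time $1$. The balls cover $\bd H_G^+$, so the open set $U$ meets each ray in a non-empty interval. A partition of unity gives a continuous section of $U \to \bd H_G^+$, and $U$ deformation retracts along the rays onto its image. It follows that $Y_G$ is homotopy equivalent to $\bd H_G^+$.

By Lemma \ref{nu}(ii) and the convexity of $d(\cdot,H_G)$, every geodesic issuing from $\xi$, or every ray normal to $\ax$, crosses $\bd H_G^+$ exactly once. So $\bd H_G^+$ is homeomorphic to $\RR^{n-1}$ in the parabolic case and to $S^{n-2} \times \RR$ in the loxodromic case.
\end{proof}

The next lemma is the only place where the proof of Theorem A uses $n \geq 4$.

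\begin{lemma}\label{big}
If $G$ is loxodromic with translation length $\ell$, then $\ell^{-1/(nb)} \leq CV_G$.
\end{lemma}

\begin{proof}
Since $V_G \geq 1$, we may assume that $\ell$ is small. By \eqref{thick} and Lemma \ref{screw}(i), $e^{-\rho} \leq C\ell^{1/(nb)}$ on every ball of $Y_G$. So the function $\Theta$ of Lemma \ref{screw}(ii) varies by at most $C\ell^{1/(nb)}$ on each of these balls. They cover $\bd H_G^+$, where $\Theta$ takes both values $0$ and $1$. Since $\Theta$ is $G$-invariant and $Y_G/G$ is connected, $1 \leq CV_G\, \ell^{1/(nb)}$.
\end{proof}

\subsection*{Filling in a tube}

The cone over $Y_G$ is of no use in the quotient, because $G$ fixes its apex. We now replace it by a contractible complex on which $G$ acts freely. Put $E=(2D+2)^2$.

\begin{theorem}[Linear filling]\label{fill}
If $G$ is loxodromic, then $Y_G$ is a subcomplex of a contractible $G$-complex $Z_G$ of dimension at most $2D+1$ such that
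\begin{enumerate}
\item[(i)]
the vertices within $8$ edges of $Y_G$ have degree at most $C$;
\item[(ii)]
$\sum_v \beta(v)^E \leq CV_G$, where the sum is over the $G$-orbits of vertices of $Z_G$.
\end{enumerate}
\end{theorem}

\begin{proof}
We join $Y_G$ to the real line by a sequence of moves. Set
$$
\kappa=\frac{1}{4nb}, \qquad \eta=\frac{\kappa}{20DE},
$$
and let $L$ be the constant of Theorem \ref{thin} for these $D$ and $\eta$. Let $\lambda$ be a large integer, and put $H_k=H_G(\nu_0\lambda^k)$. Let $m \geq 0$ be the last index with $H_m \neq \emptyset$.

\medskip
$\bullet$ {\it Choice of $\lambda$.} Outside the interior of $H_k$ we have $\nu_G<\nu_0\lambda^k$. For $k<m$, Lemma \ref{nu}(i) and (iv) show that such points are at distance at least $(\log \lambda)/(2nb)-C$ from $H_{k+1}$. By \eqref{proj}, if two of them are at distance at most $L$, their projections to $H_{k+1}$ are at distance at most
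$$
\theta=C\lambda^{-2\kappa}.
$$
These two constants $C$ do not depend on $\lambda$. Fix $\lambda=\lambda(n,b)$ so large that the above distance to $H_{k+1}$ is positive and $8\theta \leq \lambda^{-\kappa}$. From here on, constants may depend on $\lambda$.

By Lemma \ref{nu}(iii) and (iv), $H_k$ lies within distance $C$ of $H_{k+1}$ for $k<m$, and $H_m$ lies within distance $C$ of $\ax$. The maximum of $\nu_G$ is attained on $\ax$ and is comparable to $1/\ell$, so
\begin{equation}\label{lam}
C^{-1}\ell^{-1} \leq \lambda^m \leq C\ell^{-1}.
\end{equation}

\medskip
$\bullet$ {\it Moves toward the axis.} We construct connected $G$-complexes $Y_0=Y_G,Y_1,\ldots,Y_m$ of dimension at most $D$, with vertex sets $\Omega_k \subset X$, such that
\begin{enumerate}
\item[(a)]
$\Omega_k$ lies outside the interior of $H_k$ and within distance $2$ of $H_k$, and distinct orbits in $\Omega_k$ are at least $r/4$ apart;
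\item[(b)]
the edges of $Y_k$ have length at most $L$, and its degrees are at most $C\lambda^{\eta k}$;
\item[(c)]
the number $V_k$ of orbits in $\Omega_k$ is at most $\max\{1,\lambda^{-\kappa k}V_G\}$.
\end{enumerate}
These hold for $k=0$. Given $Y_k$ with $k<m$, let $\pi$ be the projection onto $H_{k+1}$. Let $\Omega_{k+1}$ be the union of a maximal family of orbits in $\pi(\Omega_k) \subset \bd H_{k+1}$ at mutual distance at least $1/4$. Choose an equivariant map $f: \Omega_k \to \Omega_{k+1}$ with $d(f(x),\pi x)<1/4$, taking $f(x)=\pi x$ whenever $\pi x \in \Omega_{k+1}$. This map is onto, and it sends adjacent vertices to points at distance at most $1/2+\theta \leq 1$. Theorem \ref{thin}, with $N=\nu_0\lambda^{k+1}$, gives a move from $Y_k$ to the connected complex $Y_{k+1}=f(Y_k')$. Properties (a) and (b) hold, with constants independent of $k$.

To check (c), suppose $V_{k+1} \geq 2$. For an orbit $O \subset \Omega_{k+1}$, consider the $G$-invariant function $x \mapsto d(\pi x,O)$ on $\Omega_k$. It takes the value $0$ and a value at least $1/4$, and it changes by at most $\theta$ along an edge. Since $Y_k$ is connected, it is less than $1/8$ on at least $1/(8\theta)$ orbits. For different $O$ these sets of orbits are disjoint. Hence $V_{k+1} \leq 8\theta V_k \leq \lambda^{-\kappa}V_k$.

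We claim that the trace of this move has
\begin{equation}\label{size}
\text{degrees} \leq C\lambda^{2D\eta k} \quad \text{and at most} \ CV_k\lambda^{2D\eta k} \ \text{orbits of vertices}.
\end{equation}
By (b), each vertex of $Y_k$ lies in at most $C\lambda^{D\eta k}$ simplices, and each simplex is cut into at most $L$ pieces. This bounds the number of orbits, as well as the degrees at the vertices of $Y_k$ and $Y_k'$. Now let $y \in \Omega_{k+1}$, and suppose $y \in f(\tau)$ for a simplex $\tau$ of $Y_k'$. Since $\pi$ moves the points of $\Omega_k$ by at most $C$, the smallest simplex of $Y_k$ containing $\tau$ has a vertex within distance $C$ of $y$. By (a), this vertex lies in one of at most $C$ orbits. So $\tau$ lies in one of at most $C\lambda^{D\eta k}$ orbits. As $G$ acts freely on $\Omega_{k+1}$, each of these contains at most $D+1$ simplices whose image contains $y$. This proves \eqref{size}.

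\medskip
$\bullet$ {\it Moves at the axis.} Every orbit in $\Omega_m$ meets a fixed ball of radius $C$ centered on $\ax$, so $V_m \leq C$. Choose a point $o_\mu$ of each orbit in this ball and map $\gamma^j o_\mu$ to $j$. This is a move, with trivial subdivision, from $Y_m$ to a complex on $\ZZ$ with at most $C\lambda^{D\eta m}$ orbits of simplices. Since $\gamma^j$ moves every point by at least $|j|\ell$, \eqref{lam} shows that these simplices have diameter at most $C\lambda^m$.

Apply Lemma \ref{short} $\lceil 1/\eta \rceil$ times, with $B=\lceil (C\lambda^m)^\eta \rceil+1$. We arrive at a complex whose simplices have diameter at most $1$. It is contained in the line $\RR$ with its integer vertices, which we take as the target of the last move. Each of the traces in this step has at most $C\lambda^{2D\eta m}$ orbits of simplices, and so satisfies \eqref{size} with $k=m$.

\medskip
$\bullet$ {\it Conclusion.} Let $Z_G$ be the union of all the traces, glued end to end. Each trace deformation retracts onto its target and the last target is $\RR$, so $Z_G$ is contractible. Its dimension is at most $2D+1$. Every edge lies in a single trace, so \eqref{size} gives (i). It also gives $\beta(v) \leq C\lambda^{8D\eta k}$ on a trace with index $k$. Since $(2D+8DE)\eta \leq \kappa/2$, we get
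$$
\sum_v \beta(v)^E \leq C\sum_{k=0}^m V_k\lambda^{\kappa k/2} \leq C\sum_{k=0}^m \big( \lambda^{-\kappa k/2}V_G+\lambda^{\kappa k/2} \big) \leq C\big(V_G+\ell^{-\kappa/2}\big),
$$
using (c) and \eqref{lam}. By Lemma \ref{big}, the right side is at most $CV_G$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Choose one $G$ in each conjugacy class. If $G$ is loxodromic, take $Z_G$ from Theorem \ref{fill}. If $G$ is parabolic, put $Z_G=Y_G$, which is contractible by Lemma \ref{collar}. Attach $\Gamma \times_G Z_G$ to $\nn_0$ along the translates of $Y_G$. The result is a $\Gamma$-complex $Z$ of dimension at most $2D+1$.

Collapsing each translate of each $Z_G$ to a point is a homotopy equivalence. So is collapsing each cone in $\nn$, and the two quotients coincide. Hence $Z$ is contractible, and $Z/\Gamma$ is homotopy equivalent to $M$.

By Theorem \ref{fill}(i), $\beta \leq C$ at the vertices of $Z$ within $4$ edges of $\nn_0$. At any other vertex, $\beta$ has the same value as in the copy of $Z_G$ containing it. Summing over $\Gamma$-orbits and using Theorem \ref{fill}(ii) and \eqref{sum}, we find $\sum_v \beta(v)^E \leq C \vol M$. Lemma \ref{deg} completes the proof.
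\end{proof}

\begin{corollary}\label{gel}
Gelander's conjecture, as stated in \S \ref{sec:intro}, is true.\end{corollary}

\begin{proof}
For arithmetic manifolds it is proved in \cite{Ge,F,FHR}. By Margulis' arithmeticity theorem this covers all $S$ of rank at least $2$, and by hypothesis it covers $\dim S=3$. For surfaces it follows from the Gauss--Bonnet formula. In the remaining cases $\dim S \geq 4$ and, after scaling, $-4 \leq K \leq -1$. Theorem A then applies.
\end{proof}

\section{Geometry of Margulis tubes without pinching}
\label{sec:geo}

In this section $M=X/\Gamma$ is closed, $n \geq 4$, and $-1 \leq K<0$. Constants depend only on $n$. Every maximal elementary subgroup $G$ is loxodromic, and the Margulis regions $T_G$ are disjoint for some $\ve=\ve(n)$. The contraction \eqref{proj} is no longer available. We use instead that the boundary of $T_G$ is simply connected, which forces many additive relations among the return times.

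\subsection*{The boundary of a tube}

Fix $G=\langle \gamma \rangle$ with translation length $\ell<\ve/4$. Along a ray normal to $\ax$, the displacement of each non-trivial element of $G$ is convex and has a strict minimum at $\ax$. So it increases strictly to infinity. Only finitely many elements of $G$ have translation length less than a given bound, so $\phi_G$ also increases strictly to infinity. Therefore the sets
$$
\Sigma=\{\phi_G=\ve/2\}, \qquad \Sigma^+=\{\ve/4 \leq \phi_G \leq 3\ve/4\}
$$
are deformation retracts of $X \sm \ax$ and have the homotopy type of $S^{n-2}$. In particular, they are simply connected.

Put $r=\ve/100$. Choose a maximal $G$-invariant $r$-separated subset $\Omega$ of $\Sigma$, and extend it to a maximal such subset $\Omega^+$ of $\Sigma^+$. Let $V$ be the number of orbits in $\Omega^+$. The balls of radius $r/2$ about the points of $\Omega^+$ are disjoint and lie in $T_G$, so
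\begin{equation}\label{V}
V \leq C \vol M.
\end{equation}

Let $Y$ be the graph on $\Omega$ in which points at distance at most $3r$ are adjacent. Let $Y^+ \supset Y$ be the $2$-complex on $\Omega^+$ whose edges and triangles are the pairs and triples of diameter at most $4r$. Both are connected, and by volume comparison $Y^+/G$ has at most $CV$ cells.

Every loop in $Y$ is null-homotopic in $Y^+$. To see this, realize its edges by geodesic segments. Since $\phi_G$ is $2$-Lipschitz, the resulting curve lies in $\Sigma^+$, and so bounds a singular disk there. Triangulate the disk so that the image of each triangle has diameter less than $r$, with the vertices of the loop among the vertices. Send each boundary vertex to the nearer end of its segment, and each interior vertex to a point of $\Omega^+$ within distance $r$. This is a simplicial null-homotopy.

Lift a spanning tree of $Y/G$ to a tree in $Y$, and fix a vertex $o$ of it. Define $\iota: \Omega \to \ZZ$ by $\iota(\gamma^j v)=j$ for $v$ in this tree. Then
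\begin{equation}\label{tree}
d(v,\gamma^{\iota(v)}o) \leq 3rV \qquad (v \in \Omega).
\end{equation}
Let $q$ be the maximum of $|\iota(v)-\iota(w)|$ over the edges $vw$ of $Y$. Since $Y$ is connected, $q \geq 1$. By \eqref{tree}, $\gamma^q$ moves $o$ by at most $CV$. The next lemma says that all the earlier iterates do so too.

\begin{lemma}\label{round}
$d(o,\gamma^j o) \leq CV$ for every integer $j$ with $|j| \leq q$.
\end{lemma}

\begin{proof}
The covering $Y^+ \to Y^+/G$ defines a homomorphism $\chi: H_1(Y^+/G;\ZZ) \to \ZZ$. An edge realizing $q$, closed up through the spanning tree, gives a loop $z_0$ in $Y/G$ with at most $V$ edges and $\chi(z_0)=q$. Let $z$ be any loop in $Y/G$ with $\chi(z)=j$.

The cycle $qz-jz_0$ is represented by a loop in $Y/G$ that lifts to a loop in $Y$. Hence it equals $\bd w$ for an integral $2$-chain $w$ in $Y^+/G$. Write $w=qw'+w''$, where $w'$ is integral and the coefficients of $w''$ lie in $[0,q)$. Then
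$$
z'=z-\bd w'=\frac{j}{q}\,z_0+\frac{1}{q}\,\bd w''
$$
is an integral cycle with $\chi(z')=j$. The last expression shows that the absolute values of its coefficients add up to at most $CV$.

Decompose $z'$ into edge loops, and insert them into a closed walk from the image of $o$ which goes around a spanning tree of $Y^+/G$. We obtain a loop with at most $CV$ edges, whose lift joins $o$ to $\gamma^j o$.
\end{proof}

\subsection*{Depth and diameter}

\begin{theorem}\label{depth}
Every point of $\Sigma$ lies within distance $CV$ of $\ax$.
\end{theorem}

\begin{proof}
Take a partition of unity $\{\psi_v\}$ on $\Sigma$ subordinate to the open balls of radius $r$ about the points $v \in \Omega$, and put $u=\sum_v \iota(v)\psi_v$. Let $\sigma: \RR \to X$ be the piecewise geodesic path with $\sigma(j)=\gamma^j o$ for $j \in \ZZ$.

If $\psi_v(x)>0$, then $|u(x)-\iota(v)| \leq q$. By Lemma \ref{round} and the convexity of balls, $\sigma(u(x))$ is within distance $CV$ of $\gamma^{\iota(v)}o$. Together with \eqref{tree}, this gives
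$$
d(x,\sigma(u(x))) \leq CV \qquad (x \in \Sigma).
$$

Consider the geodesic homotopy from the inclusion of $\Sigma$ to $\sigma \circ u$. If it missed $\ax$, the inclusion $\Sigma \hookrightarrow X \sm \ax$ would factor up to homotopy through the interval $u(\Sigma)$. This is impossible, since that inclusion is a homotopy equivalence and $S^{n-2}$ is not contractible. So some point of $\Sigma$ is within distance $CV$ of $\ax$. The same then holds for every point of $\Sigma$, by \eqref{tree} and $G$-invariance.
\end{proof}

\begin{proof}[Proof of Theorem B]
Remove from $M$ the images of the sets $\{\phi_G<\ve/2\}$ for all $G$ with translation length less than $\ve/4$. These images have disjoint closures and connected boundaries, so the remainder $M_0$ is connected. The injectivity radius of $M$ is at least $\ve/8$ at the points of $M_0$. Hence $M_0$ is covered by at most $C \vol M$ balls of radius $\ve$, and its diameter in $M$ is at most $C \vol M$.

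Every removed point lifts to a point on a normal segment from some $\ax$ to the corresponding $\Sigma$. By Theorem \ref{depth} and \eqref{V}, it is within distance $C \vol M$ of $M_0$.
\end{proof}

\section{Appendix: On reducing the degrees of a complex}

We prove Lemma \ref{deg}. The idea is to replace each vertex by a box, and to attach its neighbors along different slices of that box. Constants here depend only on $k$.

Let $Z'$ be the quotient by $\Gamma$ of the second barycentric subdivision of $Z$. It is a simplicial complex homeomorphic to $Z/\Gamma$. A vertex $u$ of $Z'$ comes from a simplex of the first subdivision, and we call the dimension $c(u) \in \{0,\ldots,k\}$ of that simplex its color. Adjacent vertices have different colors.

Label the vertices of $Z'$ in turn, giving $u$ the least positive integer $\iota(u)$ not yet used within $2$ edges of $u$. Let $N_u$ be the largest label of $u$ and its neighbors. It is at most the number of vertices within $3$ edges of $u$. For a vertex $u$ and a simplex $\sigma$ of $Z'$, put
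$$
W_u=\{ x=(x_0,\ldots,x_k) \in [1,N_u]^{k+1} : x_{c(u)}=\iota(u) \}, \qquad W_\sigma=\bigcap_{u \in \sigma} W_u.
$$
Each $W_\sigma$ is a non-empty box with integer corners, because the vertices of $\sigma$ have distinct colors and $\iota(u') \leq N_u$ for any two of them. Define
$$
W=\bigcup_\sigma \sigma \times W_\sigma \subset Z' \times \RR^{k+1}.
$$
This is a polyhedral complex whose cells are products of simplices and unit lattice cubes.

The part of $W$ over a closed simplex $\sigma$ is $\bigcup_{\tau \subset \sigma} \tau \times W_\tau$. It deformation retracts linearly onto $\sigma \times \{x\}$ for any $x \in W_\sigma$, so it is contractible. By induction over the simplices, the projection $W \to Z'$ is a homotopy equivalence.

Suppose a cell over $\sigma$ contains the vertex $(u,x)$ of $W$. Then every vertex $u'$ of $\sigma$ is equal or adjacent to $u$ and satisfies $\iota(u')=x_{c(u')}$. Since $u$ and its neighbors have distinct labels, there are at most $k+1$ such $u'$. So each vertex of $W$ lies in at most $C$ cells, and the barycentric subdivision of $W$ is a $(C, \, C\sum_u N_u^k)$-complex.

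It remains to estimate this sum. Assign to each vertex of the second subdivision of $Z$, equivariantly, a vertex of the smallest simplex of $Z$ containing it. Adjacent vertices are assigned equal or adjacent vertices, and at most $C(1+\deg v)^k$ vertices are assigned to $v$. So if a lift of $u$ is assigned to $v$, then $N_u \leq C\beta(v)^{k+1}$. Therefore
$$
\sum_u N_u^k \leq C\sum_v \beta(v)^{k+k(k+1)} \leq C\sum_v \beta(v)^{(k+1)^2},
$$
which proves the lemma. \qed

\end{document}
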